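\documentclass{amsart}
\usepackage[letterpaper, margin=1.3in]{geometry}
\usepackage{amssymb, MnSymbol, enumitem, hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hpsi}{\hat{\psi}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\mir}{\mathrm{mir}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\CR}{\mathrm{CR}}
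\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\inner}[1]{\langle #1 \rangle}
\newcommand{\double}[1]{\left\llangle #1 \right\rrangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Remodeling Conjecture with Descendants in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fang, Liu, Yu and Zong proved the Remodeling Conjecture with descendants for toric Calabi-Yau 3-orbifolds and their Calabi-Yau torus. We extend it to semi-projective toric Calabi-Yau orbifolds of every dimension $r\ge 3$, and to the full torus. The mirror curve is replaced by the mirror hypersurface, fibered over $\bC^*$ by a monomial. We show that its local system of vanishing cycles carries a unique normalized bidifferential with a pole of order $r-1$ on the diagonal. This bidifferential defines a topological recursion, which for $r=3$ is that of Chekhov-Eynard-Orantin. The Laplace transforms of the resulting invariants along integral mirror cycles are the all-genus equivariant descendant Gromov-Witten invariants with $K$-theoretic framings.
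\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Remodeling in dimension three}
The Remodeling Conjecture \cite{BKMP} computes the Gromov-Witten invariants of a toric Calabi-Yau 3-orbifold in all genera by topological recursion \cite{EO07} on its mirror curve. It was proved for manifolds in \cite{EO15} and for orbifolds in \cite{FLZ}. Fang-Liu-Yu-Zong \cite{FLYZ} proved a descendant version. They identified a $K$-group of equivariant sheaves with a group of relative 1-cycles on the mirror curve, and showed that descendant invariants are Laplace transforms of the recursion invariants $\omega_{g,n}$ along these cycles. Their theorem requires that the dimension be three and that the torus preserve the Calabi-Yau form. The later extensions to several branes \cite{FLYZ26} and to non-toric targets of type $D$ \cite{FLM, FL} also concern Calabi-Yau actions on 3-folds.

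\subsubsection{Beyond mirror curves}
These two hypotheses are what make the mirror a curve. Zong \cite[Section 1.1]{Zong} raised the problem of extending the recursion, and with it the conjecture, to higher dimensions. In genus zero much is known in every dimension: the mirror theorem \cite{CCIT15, CCIT20}, and the equality of central charges with periods in several settings \cite{Iritani, Fang, AFW, Han}.

In higher genus, every semi-simple cohomological field theory is computed by a recursion on a union of formal discs \cite{DOSS, Eynard}. The input of that recursion is the $R$-matrix of the theory. A remodeling theorem says more: the input is determined by the global geometry of the mirror, because the bidifferential $\omega_{0,2}$ is characterized by its poles and periods. Milanov wrote the local recursion in terms of vanishing cycles \cite{Milanov12} and made it global for simple singularities \cite{Milanov15}. Global curves for other conformal Frobenius manifolds are constructed in \cite{DNOPS, XZ}. Equivariant quantum cohomology at fixed weights is not conformal, so these results do not apply to it. In dimension five the equivariant theory contains the refined invariants of Brini-Schuler \cite{BS}; Schuler \cite{Schuler} computed it by the topological vertex when each fixed point has a pair of opposite weights.

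In this paper we remove both hypotheses. We view the mirror curve as a branched cover of $\bC^*$, keep the base, and replace the sheets by the vanishing cycles of a higher-dimensional fibration.

\subsection{Main results}
Let $\cX$ be a semi-projective toric Calabi-Yau orbifold of dimension
$$r=d+2\ge 3 ,$$
and write $\ii=\sqrt{-1}$. Let $u$ be a generic primitive cocharacter of the Calabi-Yau torus. As in \cite{FLYZ}, let $K^+$ be the $K$-group of $u$-equivariant sheaves with bounded below support, let $\kappa_z$ be the $K$-theoretic framing, and set
$$
Z_{g,n}(\cE_1,\dots,\cE_n)=\double{\frac{\kappa_{z_1}(\cE_1)}{z_1(z_1+\hpsi)},\dots,\frac{\kappa_{z_n}(\cE_n)}{z_n(z_n+\hpsi)}}_{g,n}.
$$
The mirror is a hypersurface $M=\{H=0\}\subset(\bC^*)^{d+1}$ with coefficients near the limit point of $\cX$, and all identities below hold under the mirror map. Let $\tM$ be the cyclic cover on which $\hx=-\log X^u$ is defined. Let $\varpi$ be the $d$-form on $M$ obtained by dividing the invariant volume form of the torus by $d\log X^u$.

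\begin{theorem}[=Theorem \ref{thm:genus0}; genus-zero descendant mirror theorem]\label{intro:genus0}
There is an isomorphism
$$\mir^+:K^+\to H_d(\tM,\Re(\hx)\gg0;\bZ)$$
such that $Z_{0,1}(\cE)=2\pi\ii\, z\int_{\mir^+(\cE)}e^{-\hx/z}\varpi$.
\end{theorem}

The function $\hx$ is a Lefschetz fibration. Over its regular values $\lambda$, the vanishing cycles span a local system $V$ of finite rank, with an intersection pairing $\inner{-,-}$. Our differentials are functions $f_\alpha(\lambda)\,d\lambda$ that are linear in a flat section $\alpha$ of $V$ and invariant under deck transformations. An \emph{A-cycle} is a class $\mir^+(\cE)$, with $\cE\in K^+\otimes\bC$, such that $\kappa_z(\cE)=O(z)$ as $z\to\infty$. This is a topological condition. When $\cX$ is a manifold, it says that the equivariant Chern character of $\cE$ vanishes in degrees at most $d$, as it does for a sheaf supported on a curve.

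\begin{theorem}[=Theorem \ref{thm:B}; fundamental bidifferential]\label{intro:B}
There is a unique bidifferential $B_{\alpha\beta}(\lambda,\mu)\,d\lambda\, d\mu$ with the following properties as a function of $\lambda$.
\begin{enumerate}[label=(\roman*)]
\item Away from the critical values its only poles are at $\mu+2\pi\ii\bZ$, and near $\mu$
$$B_{\alpha\beta}(\lambda,\mu)=\frac{d!\,(2\pi\ii)^{d-1}\inner{\alpha,\beta}}{(\lambda-\mu)^{d+1}}+\text{holomorphic}.$$
\item At a critical value $\lambda_0$ it is admissible (Definition \ref{def:admissible}) and $O(|\lambda-\lambda_0|^{-d/2})$.
\item It decays exponentially as $\Re(\lambda)\to\pm\infty$.
\item $\int_A\lambda^jB\,d\lambda=0$ for every A-cycle $A$ and $0\le j<d$.
\end{enumerate}
Moreover, $B_{\alpha\beta}(\lambda,\mu)=B_{\beta\alpha}(\mu,\lambda)$.
\end{theorem}

From $\varpi$ and $B$, the residue formula \eqref{eqn:TR} produces multidifferentials $\omega_{g,n}$. Their definition uses only the fibration, the form $\varpi$ and the A-cycles.

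\begin{theorem}[=Theorem \ref{thm:main}; all-genus descendant mirror theorem]\label{intro:main}
For $g\ge0$, $n\ge1$, $\cE_j\in K^+$ and $z_j>0$,
\begin{equation}\label{eqn:main}
Z_{g,n}(\cE_1,\dots,\cE_n)=(-1)^{g-1+n}\prod_{j=1}^n\bigl(2\pi\ii\,z_j^{d-1}\bigr)\int_{\mir^+(\cE_1)}\!\!\cdots\int_{\mir^+(\cE_n)}e^{-\sum_j\lambda_j/z_j}\,\omega_{g,n}.
\end{equation}
\end{theorem}

For $r=3$, the system $V$ consists of the divisors of degree zero in the fibers of $\hx$ on the mirror curve. Then (i)--(iv) are the classical conditions, \eqref{eqn:TR} is the Chekhov-Eynard-Orantin recursion, and \eqref{eqn:main} is the formula of \cite[Theorem 1.4]{FLYZ} at integral weights. For a new example, take $\cX=\bC^5$ and $u=(-1,-1,-1,-1,4)$. The fibers are the open mirror quartic surfaces $(y_1+\dots+y_4)^4=e^{-\lambda}y_1y_2y_3y_4$, and the recursion on this K3 family computes the Hodge integrals with insertion $\Lambda_g^\vee(-1)^4\Lambda_g^\vee(4)$.

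Now let $u$ be a generic primitive cocharacter of the \emph{full} torus, and let $\epsilon$ be the sum of its tangent weights at a fixed point. Replacing $u$ by $-u$ if necessary, assume $\epsilon>0$. The fibration is now $X^{\bar u}(-H)^{-\epsilon}$ on the complement of $M$, where $\bar u$ is the projection of $u$ to the Calabi-Yau lattice. The recursion acquires one explicit scalar factor, the Stirling series of $\Gamma(\epsilon/z)$.

\begin{theorem}[=Theorem \ref{thm:full}; full torus]\label{intro:full}
For these data, and $g,n,\cE_j,z_j$ as above,
\begin{multline}\label{eqn:full}
Z_{g,n}(\cE_1,\dots,\cE_n)=(-1)^{n}\epsilon^{1-g}\prod_{j=1}^n\Bigl(z_j^{r-3}e^{\pi\ii\epsilon/z_j}\,\Gamma(\epsilon/z_j)\Bigr)\\
\times\int_{\mir^+(\cE_1)}\!\!\cdots\int_{\mir^+(\cE_n)}e^{-\sum_j\lambda_j/z_j}\,\omega^\epsilon_{g,n}.
\end{multline}
If $u$ lies in the support of the fan, then $K^+$ is the whole equivariant $K$-group, so there is no support condition.
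\end{theorem}

Already for $r=3$ this goes beyond \cite{FLYZ}. In that case the fibers are curves and $V$ lies in their first homology.

\begin{remark}
The construction needs $u$ to be integral, so that $V$ has finite rank, whereas \cite{FLYZ} allows complex weights. Each Gromov-Witten invariant is a rational function of $u$, and generic primitive cocharacters are Zariski dense. The theorems therefore determine all equivariant descendant invariants. We do not treat toric orbifolds that are not Calabi-Yau.
\end{remark}

\subsection{Outline of the paper}
Sections \ref{sec:geometry} and \ref{sec:GW} fix notation and state the results we quote from Gromov-Witten theory. Section \ref{sec:charges} locates the poles of central charges. Sections \ref{sec:mirror} and \ref{sec:genus0} prove Theorem \ref{intro:genus0}. Section \ref{sec:B} contains the main new step. There we take Laplace transforms towards both ends of $\bC^*$ and apply Liouville's theorem to classify normalized differentials; Theorem \ref{intro:B} follows. Section \ref{sec:allgenus} proves Theorems \ref{intro:main} and \ref{intro:full}. The plan of comparing $R$-matrices and then graph sums is that of \cite{FLZ, FLYZ}.

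\section{Geometry of toric Calabi-Yau orbifolds}\label{sec:geometry}

\subsection{Fans and weights}
Let $N$ be a lattice of rank $r$ with a surjection $\deg:N\to\bZ$. Let $P$ be a lattice polytope of dimension $r-1$ in $\{\deg=1\}$, with lattice points $b_1,b_2,\dots$, and let $C$ be the cone over $P$. A regular lattice triangulation of $P$ defines the fan of $\cX$, whose torus is $\bT=N\otimes\bC^*$.

We identify a cone with the set of indices of its rays. The letter $\sigma$ denotes a maximal cone, $\fp_\sigma$ its fixed point, and $G_\sigma=N/\sum_{i\in\sigma}\bZ b_i$ its stabilizer. For $c\in N_\bC$ we write $c=\sum_{i\in\sigma}c_ib_i$; the cone will be clear from the context. The set $\Bx(\sigma)=\{v\in N:0\le v_i<1\}$ represents $G_\sigma$, and the age of $v$ is $\deg v$. The normalized volume of $P$ is $E=\sum_\sigma|G_\sigma|$.

Let $u\in N$ be primitive. Its coordinates $w_i=u_i$ are the tangent weights at $\fp_\sigma$. We call $u$ \emph{generic} if, for every $\sigma$, the $w_i$ are non-zero and, when $r$ is even, have distinct absolute values. We always assume this. Until Section \ref{sec:full} we also assume $\deg u=0$, that is, $\sum_iw_i=0$.

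Let $\bH$ be $H^*_{\CR,\bT}(\cX;\bC)$ with the equivariant parameters evaluated at $u$. It has the fixed point basis $\one_{\sigma,v}$, $v\in\Bx(\sigma)$. The class $\one_{\sigma,v}$ pairs only with the class of the inverse sector at $\fp_\sigma$, and the value of this pairing is $|G_\sigma|^{-1}\prod_{v_i=0}w_i^{-1}$. We fix an orthonormal basis $\phi_1,\dots,\phi_E$ of $\bH$. Cohomological degrees are complex degrees, and throughout
$$s=1/z.$$

\subsection{Parameters}
The mirror has a coefficient $a_j$ for each $b_j$. If $b_j$ spans a ray, then $a_j\ne0$ and we choose $\log a_j$. We assume that all the quantities
$$q_{\sigma,j}=a_j\prod_{i\in\sigma}a_i^{-(b_j)_i},\qquad j\notin\sigma,$$
are sufficiently small, depending on $\cX$ and $u$. Since the triangulation is regular, they all have positive degree for some grading of the monomials in $a$. A \emph{series in $q$} is a power series in these quantities, with exponents of bounded denominator. Such series form an integral domain and have a value at $q=0$. For $c\in C\cap N$ we put $a^c=\prod_{i\in\sigma}a_i^{c_i}$, where $\sigma$ is any maximal cone containing $c$.

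\subsection{Sheaves with bounded support}
Let $\cX^+$ (resp.\ $\cX^-$) be the locus of points that have a limit under $u:\bC^*\to\bT$ at $0$ (resp.\ $\infty$). These are the bounded below and bounded above loci of \cite[Appendix A]{FLYZ}. Let $K^\pm$ be the Grothendieck group of $u$-equivariant coherent sheaves supported on $\cX^\pm$. It is a module over the representation ring $\bZ[t^{\pm1}]$ of $\bC^*$. Put $\sigma^+=\{i\in\sigma:w_i<0\}$, and let $\cV(\sigma^+)$ be the corresponding orbit closure. A \emph{point class} is a class $\cO_{\fp_\sigma}\otimes\cL$, with $\cL$ an equivariant line bundle.

\begin{lemma}\label{lem:K}
\begin{enumerate}[label=(\alph*)]
\item $K^+$ is free over $\bZ[t^{\pm1}]$ on the $E$ classes $\cO_{\cV(\sigma^+)}\otimes\cL$, where $\cL$ runs through lifts of the characters of $G_\sigma$. Their restrictions to the fixed points form a block triangular matrix.
\item For every equivariant class $\cE$ there is a product $\varrho(t)$ of factors $1-t^k$, $k\neq0$, such that $\varrho\,\cE$ agrees at the fixed points with an integral combination of point classes.
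\end{enumerate}
\end{lemma}

\begin{proof}
The locus $\cX^+$ is the union of the attracting cells of the fixed points. The cell of $\fp_\sigma$ is the quotient of a vector space by $G_\sigma$. Its closure is $\cV(\sigma^+)$, and the moment map of $u$ is larger at the other fixed points of this closure. This gives triangularity, and the localization sequence and homotopy invariance give generation. At $\fp_\sigma$, a power of the line bundle $\cO(-D_i)$, $i\in\sigma$, equals $t^k$ for some $k\ne0$. So $1-\cO(-D_i)$ divides $1-t^k$ there. By the Koszul resolution, this gives both linear independence and (b).
\end{proof}

\section{Gromov-Witten theory}\label{sec:GW}

\subsection{Descendants and ancestors}
We use the correlators $\double{\cdots}_{g,n}$ of \cite[Section 3.1]{FLYZ}, with the same unstable terms, at Novikov variable $1$ and at the point $\tau\in H^2_{\CR,\bT}(\cX)$ given by the mirror map below. They may be evaluated at $u$. Indeed, the moduli spaces are proper over the affinization of $\cX$, in which $u$ fixes only the origin. Define $S$ by
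$$(\phi,S\gamma)=-\double{\phi,\frac{\gamma}{z+\hpsi}}_{0,2}.$$
Then $S=1+O(s)$, and $F=S\gamma$ solves the quantum differential equation
\begin{equation}\label{eqn:QDE}
dF=-s\,d\tau\star F .
\end{equation}
For $2g-2+n>0$, let $\sA_{g,n}(x_1,\dots,x_n)\in\bH^{\otimes n}[x_1,\dots,x_n]$ be the polynomial whose coefficient of $\prod x_j^{k_j}$ is dual to the ancestor correlator with insertions $\bar\psi_j^{k_j}$. Put $F_j=S\gamma_j$, evaluated at $s_j=1/z_j$. The correlator with insertions $\gamma_j/(z_j(z_j+\hpsi))$ equals
\begin{equation}\label{eqn:ancestor}
(\one,F_1),\qquad-\frac{s_1^2s_2^2}{s_1+s_2}(F_1,F_2),\qquad(s_1\cdots s_n)^2\bigl(\sA_{g,n}(-s_1,\dots,-s_n),F_1\otimes\dots\otimes F_n\bigr)
\end{equation}
for $(g,n)=(0,1)$, for $(g,n)=(0,2)$, and in the stable range, respectively \cite{Givental, Zong}.

\subsection{Givental's formula}
Let $B_k$ be the Bernoulli polynomials, and set
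$$\sG_y(x)=\exp\sum_{k\ge1}\frac{(-1)^{k+1}B_{k+1}(y)}{k(k+1)}x^k .$$
This is the series in Stirling's formula for $\Gamma(x^{-1}+y)$. It satisfies $\sG_{y+1}(x)=(1+yx)\sG_y(x)$ and $\sG_0(x)\sG_0(-x)=1$.

Quantum cohomology is semi-simple. Let $e_p$ be its normalized idempotents and $\mathsf u_p$ its canonical coordinates. An index $p$ is given by a cone $\sigma$ and a choice of the logarithms $\log w_i$, where two choices are identified if they give the same function $v\mapsto\prod_iw_i^{v_i}$ on $\Bx(\sigma)$.

\begin{theorem}[Givental \cite{Givental}, Zong \cite{Zong}]\label{thm:Givental}
The ancestors $\sA_{g,n}$ are given by Givental's graph sum for a matrix $R(z)=1+O(z)$ whose coefficients are series in $q$. The vectors $R_p(z):=R(-z)e_p$ have the following properties. The series $e^{-s\mathsf u_p}R_p$ solves \eqref{eqn:QDE}, and $(R_p(-z),R_{p'}(z))=\delta_{pp'}$. At $q=0$, the vector $R_p$ is supported at the corresponding point $\fp_\sigma$ and
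\begin{equation}\label{eqn:classical}
(\one_{\sigma,v},R_p)=\pm\frac1{|G_\sigma|}\prod_{i\in\sigma}w_i^{v_i-1/2}\,\sG_{v_i}(z/w_i),
\end{equation}
with a sign independent of $v$.
\end{theorem}

\subsection{The genus-zero mirror theorem}
Let $c\in C\cap N$. Given $\sigma$ and non-negative integers $n=(n_j)_{j\notin\sigma}$, write
$$\xi=su+c+\sum_{j\notin\sigma}n_jb_j .$$
Define $I_c$ by its components in the fixed point basis:
\begin{equation}\label{eqn:I}
I_c\big|_{\sigma,v}=z^{\deg c-\deg v}\sum_n\ \prod_{j\notin\sigma}\frac{(-a_j)^{n_j}}{n_j!}\prod_{i\in\sigma}a_i^{-\xi_i}\frac{\Gamma(\xi_i)}{\Gamma(sw_i+v_i)}.
\end{equation}
The sum is over those $n$ for which $c+\sum n_jb_j$ and $v$ have the same class in $G_\sigma$. By the reflection formula, it is $\prod_i\Gamma(1-sw_i-v_i)$ times a $\Gamma$-series of \cite{GKZ89}. For small $q$, that series converges locally uniformly in $su+c\in N_\bC$. The mirror map is defined by $I_0=\one-s\tau+O(s^2)$. Let $S^*$ be the adjoint of $S$.

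\begin{theorem}[{Coates-Corti-Iritani-Tseng \cite{CCIT15}, \cite[Theorem 4.28]{CCIT20}}]\label{thm:CCIT}
Regard $u$ as a variable. Then $a^cI_c=S^*\Theta_c$, where $\Theta_c$ is a series in $q$ whose coefficients are homogeneous elements of $H^*_{\CR,\bT}(\cX)[z]$ of degree $\deg c$.
\end{theorem}

We have $\Theta_0=\one$. At $q=0$, formula \eqref{eqn:I} gives
\begin{equation}\label{eqn:Theta0}
\Theta_c\big|_{\sigma,v}=\prod_{i\in\sigma}\ \prod_{\nu=v_i,v_i+1,\dots,c_i-1}(w_i+\nu z)
\end{equation}
if $c$ lies in $\sigma$ and has class $v$ in $G_\sigma$, and zero otherwise.

\begin{lemma}\label{lem:basis}
There is a set $\cC\subset C\cap N$, containing $0$, such that the $\Theta_c$ for $c\in\cC$ form a $\bC[z]$-basis of $\bH[z]$. For $\phi\in\bH$,
\begin{equation}\label{eqn:basis}
S^*\phi=\sum_{c\in\cC}\pi_c(z)I_c,\qquad\deg_z\pi_c\le d+1-\deg c,\qquad\deg_z\pi_0\le d .
\end{equation}
The coefficients of the polynomials $\pi_c$ converge. Hence $S$ is meromorphic in $s\in\bC$ and holomorphic at $s=0$. Its determinant is the exponential of a linear function of $s$.
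\end{lemma}

\begin{proof}
Keep $u$ variable. At $q=z=0$ the $\Theta_c$ are the Stanley-Reisner monomials. They span $H^*_{\CR,\bT}(\cX)$, which is a free module with generators in degrees at most $r-1$. Choose $\cC$ so that the corresponding monomials form a basis. By homogeneity, the determinant of $(\Theta_c)_{c\in\cC}$ in this basis is a series in $q$ alone, with constant term $1$. So for each basis element $\phi$ we have $S^*\phi=\sum\pi_cI_c$, with $\pi_c$ homogeneous in $(u,z)$ of degree $\deg\phi-\deg c$.

Now take the component in $H^0$ of the non-equivariant limit. For $c\ne0$, each untwisted term of \eqref{eqn:I} has an index $i$ with $\xi_i-sw_i\ge1$, and so is divisible by $w_i$. The component of $I_c$ is therefore $\delta_{c,0}$. The component of $S^*\phi=\phi+O(s)$ vanishes by homogeneity if $\deg\phi>0$. Thus $\pi_0$ has no term $z^{d+1}$.

Multiply \eqref{eqn:basis} by $e^{s\sum D_i\log a_i}$ and keep the non-negative powers of $z$. The result is a finite square linear system for the coefficients of the $a^{-c}\pi_c$. It has convergent entries and is invertible at $q=0$, which proves convergence. Finally, $\log\det S$ is linear in $s$ by \eqref{eqn:QDE}, since $e^{s\sum D_i\log a_i}S^*=1$ at $q=0$.
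\end{proof}

\section{Central charges of coherent sheaves}\label{sec:charges}

Put $\ch_\sigma(\cO(\sum k_iD_i);\xi)=\exp(-2\pi\ii\sum_{i\in\sigma}k_i\xi_i)$ and extend additively. In particular, $t$ acts as $e^{-2\pi\ii s}$. The framing of \cite{FLYZ}, which is the Gamma class times the twisted Chern character, is
\begin{equation}\label{eqn:kappa}
\kappa_z(\cE)\big|_{\sigma,v}=z^{r-\deg v}\,\ch_\sigma(\cE;su-v)\prod_{i\in\sigma}\Gamma(1+sw_i-v_i).
\end{equation}
Equivalently,
\begin{equation}\label{eqn:kappapair}
(\kappa_z(\cE),\one_{\sigma,v})=\frac{z^{\deg v}}{|G_\sigma|}\,\ch_\sigma(\cE;su+v)\prod_{i\in\sigma}\Gamma(sw_i+v_i).
\end{equation}
Set $F(\cE)=S\kappa_z(\cE)$ and $\Phi_c(\cE)=s^{\deg c}(\kappa_z(\cE),I_c)$. Then
\begin{equation}\label{eqn:Phi}
\Phi_c(\cE)=\sum_\sigma\frac1{|G_\sigma|}\sum_n\ch_\sigma(\cE;\xi)\prod_{j\notin\sigma}\frac{(-a_j)^{n_j}}{n_j!}\prod_{i\in\sigma}a_i^{-\xi_i}\Gamma(\xi_i).
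\end{equation}
We have $(\Theta_c,F(\cE))=a^cz^{\deg c}\Phi_c(\cE)$. So for $s\ne0$, the vectors $F(\cE)$ and $(\Phi_c(\cE))_{c\in\cC}$ differ by an invertible holomorphic matrix. Since \eqref{eqn:Phi} depends only on $su$, statements about $K^-$ follow from those about $K^+$ on replacing $(u,s)$ by $(-u,-s)$.

\begin{proposition}\label{prop:charges}
Let $\cE_1,\dots,\cE_E$ be a basis of $K^\pm$. The vectors $F(\cE_k)$ are holomorphic and form a basis of $\bH$ for $\pm s\notin\bR_{\le0}$. For $K^+$, there is a real constant $\nu$ with
$$\bigl|\det\bigl(\phi_l,F(\cE_k)\bigr)\bigr|\sim(2\pi z)^{rE/2}e^{\nu s}\qquad(s\to+\infty).$$
\end{proposition}

\begin{proof}
It suffices to treat the basis of $K^+$ in Lemma \ref{lem:K}. Let $\cE=\cO_{\cV(\sigma_0^+)}\otimes\cO(\sum k_iD_i)$, and replace $su+c$ in \eqref{eqn:Phi} by a variable $\gamma\in N_\bC$. Only the cones $\sigma\supset\sigma_0^+$ contribute. The term indexed by $(\sigma,n)$ has simple poles along the hyperplanes $\xi_i=-n_i$, where $i\in\sigma\setminus\sigma_0^+$ and $n_i\in\bZ_{\ge0}$. Let $\rho=\sigma\setminus\{i\}$, and let $\ell=\pm\det(-,(b_j)_{j\in\rho})$ have the sign for which $\ell(b_i)>0$. The polar part of $a_i^{-\xi_i}\Gamma(\xi_i)/|G_\sigma|$ is
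$$\frac{(-a_i)^{n_i}}{n_i!}\cdot\frac1{\ell\bigl(\gamma+\sum_{j\notin\rho}n_jb_j\bigr)}.$$
If $\rho$ is an interior wall, the cone on its other side contributes the same polar term with $\ell$ replaced by $-\ell$, so the pole cancels. If $\rho$ lies in the boundary of $C$, then $\ell\ge0$ on $C$, so the pole lies in $\{\ell(\gamma)\in\bR_{\le0}\}$. In this case $\ell(u)>0$, because $\ell$ vanishes on $\sigma_0^+$. Hence $\Phi_c(\cE)$ has poles only for $s\in\bR_{\le0}$.

By Lemma \ref{lem:basis}, it remains to study the determinant of the vectors $\kappa_z(\cE_k)$. The matrix \eqref{eqn:kappapair} is block triangular. With $\xi=su+v$, its diagonal block at $\sigma$ has entries
$$e^{-2\pi\ii\sum k_i\xi_i}\cdot\frac{z^{\deg v}}{|G_\sigma|}\prod_{w_i>0}\Gamma(\xi_i)\prod_{w_i<0}\frac{-2\pi\ii\,e^{\pi\ii\xi_i}}{\Gamma(1-\xi_i)}.$$
Up to exponentials in the rows, the first factor is the character table of $G_\sigma$, whose determinant has modulus $|G_\sigma|^{|G_\sigma|/2}$. The second factor depends only on $v$ and has no zeros off $\bR_{\le0}$. This proves invertibility.

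By Stirling's formula and $\sum w_i=0$, the modulus of the second factor is asymptotic to
$$|G_\sigma|^{-1}(2\pi z)^{r/2}\,e^{s\sum w_i\log|w_i|}\prod_i|w_i|^{v_i-1/2}.$$
Pairing each $v$ with its inverse gives $\prod_v\prod_i|w_i|^{v_i-1/2}=\prod_v\prod_{v_i=0}|w_i|^{-1/2}$. So the constant in the determinant of the block is the square root of the modulus of the Gram determinant of the $\one_{\sigma,v}$. It disappears in an orthonormal basis.
\end{proof}

\begin{lemma}\label{lem:Aclasses}
\begin{enumerate}[label=(\alph*)]
\item For $\cE\in K^\pm$, the vector $s^{d+1}F(\cE)$ is holomorphic at $s=0$.
\item There are $E$ classes $\cE\in K^+\otimes\bC$ for which the vectors $s\kappa_z(\cE)$ are holomorphic at $s=0$ and form a basis there.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $u\notin\pm C$, the loci $\cX^\pm$ are proper closed substacks, so $\cE$ has rank zero. Part (a) now follows from \eqref{eqn:kappa}.

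For (b), fix $\sigma$ and $v\in\Bx(\sigma)$. At $s=0$ the characters of the $\cO(D_i)$ separate the sectors of $\cX$. By interpolation, some polynomial $e_v$ in these line bundles has character $1+O(s^r)$ on the sector $v$ and $O(s^r)$ on all others. Let $k=\#\{i\in\sigma^+:v_i=0\}$. Some $w_i$ is positive, so the integer $\deg v+k$ is less than $r$. Take
$$\cE=(1-t)^{r-1-\deg v-k}\,e_v\,\cO_{\cV(\sigma^+)}.$$
By \eqref{eqn:kappa}, $s\kappa_z(\cE)$ is holomorphic at $0$. Its value is a combination of the $\one_{\sigma',v}$ with $\sigma'\supset\sigma^+$, in which $\one_{\sigma,v}$ occurs. These values form a basis by triangularity.
\end{proof}

\section{Mirror hypersurfaces and oscillatory integrals}\label{sec:mirror}

\subsection{The Lefschetz fibration}
Let $N'=\ker(\deg)$, and put $\bar c=c-(\deg c)b_1$ for $c\in N$. On the torus $\check T=\mathrm{Hom}(N',\bC^*)$, of dimension $d+1$, set
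$$H=\sum_ja_jX^{\bar b_j},\qquad M=\{H=0\},\qquad\hx=-\log X^u,\qquad\Omega=\bigwedge_{k=1}^{d+1}d\log X_k .$$
Choose a cocharacter $m$ of $\check T$ with $m(u)=1$, and let $\varpi=\iota_m\Omega|_M$. On the cover $\tM$, let $t$ act by the deck transformation $\hx\mapsto\hx+2\pi\ii$. We also use the torus $\bC^*\times\check T$, with monomials $Y^c=Y_0^{\deg c}X^{\bar c}$, and the potential $W=Y_0H+\hx$. In the variables $y_i=a_iY^{b_i}$, $i\in\sigma$,
\begin{equation}\label{eqn:W}
W=\sum_{i\in\sigma}\bigl(y_i-w_i\log(y_i/a_i)\bigr)+\sum_{j\notin\sigma}q_{\sigma,j}\prod_{i\in\sigma}y_i^{(b_j)_i}.
\end{equation}

\begin{lemma}
The variety $M$ is smooth. The map $X^u:M\to\bC^*$ is a Lefschetz fibration with $E$ critical points and no singularities at infinity.
\end{lemma}

\begin{proof}
For small $q$, the monomial of the principal $A$-determinant attached to our triangulation dominates the others \cite[Chapter 10]{GKZ94}. So for every face $Q$ of $P$, including $P$, the truncation $H_Q$ defines a smooth hypersurface.

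Split $\check T=\bC^*\times(\bC^*)^d$ with first coordinate $X^u$. Compactify the second factor by a smooth projective fan that refines the normal fan of the projection of $P$ along $u$. The closure of $M$ meets a boundary stratum in $\{H_Q=0\}$ for a proper face $Q$. Since the weights are non-zero, $u$ is not parallel to $Q$. Hence some one-parameter subgroup preserves $\{H_Q=0\}$ and moves $X^u$. So the closure is smooth, proper over $\bC^*$ and transverse to the boundary, and $X^u$ is a submersion on every boundary stratum. Ehresmann's theorem gives local triviality at infinity. Each component of the critical locus is compact and affine, hence a point.

By Lagrange multipliers, the critical points correspond to those of $W$, and so does non-degeneracy. There are at most $E$ of them by Kouchnirenko's bound. For each $\sigma$, formula \eqref{eqn:W} gives $|G_\sigma|$ non-degenerate critical points near $y_i=w_i$. These are distinct for different $\sigma$, because at them $a_jY^{b_j}$ is small exactly for $j\notin\sigma$.
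\end{proof}

Thus the critical points are labeled by the same indices $p$ as the idempotents. Lift them to $\tM$, with critical values $\lambda_p$, and let $\Delta=\bigcup_p(\lambda_p+2\pi\ii\bZ)$. Different critical points may have the same value. Choose a small angle $\vartheta$ such that distinct points of $\Delta$ lie on distinct lines of direction $e^{\ii\vartheta}$. The thimbles $\Gamma_p^\pm$ over the rays $\lambda_p\pm e^{\ii\vartheta}\bR_{\ge0}$ form a $\bZ[t^{\pm1}]$-basis of
$$\cH^\pm=H_d(\tM,\pm\Re(\hx)\gg0;\bZ).$$

Let $M_\lambda=\hx^{-1}(\lambda)$, and let $V_\lambda\subset H_{d-1}(M_\lambda;\bC)$ be the span of the vanishing cycles. We choose the sign of the intersection pairing so that the counterclockwise monodromy around a critical value is
\begin{equation}\label{eqn:PL}
\alpha\mapsto\alpha-\sum_p\inner{\alpha,\delta_p}\delta_p .
\end{equation}
Here the sum is over the critical points with that value, whose vanishing cycles $\delta_p$ are mutually orthogonal. The pairing is $(-1)^{d-1}$-symmetric, and $\inner{\delta_p,\delta_p}=2$ when $d$ is odd.

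We use the following standard facts about the periods $\int_\alpha\eta/d\hx$ of an algebraic $d$-form $\eta$; see \cite{AGV, Deligne}. Near a critical value $\lambda_0$, with $x=\lambda-\lambda_0$, they are $o(|x|^{-1})$, and the period over $\delta_p$ lies in $x^{d/2-1}\bC\{x\}$. For $\pm\Re(\lambda)\gg0$ they are convergent sums of terms
\begin{equation}\label{eqn:Nilsson}
\lambda^ke^{\mp\nu\lambda},
\end{equation}
where $k$ is bounded, and $\nu$ is rational, bounded below, and of bounded denominator. The last fact is the regularity and monodromy theorem. In particular, $\int_\Gamma e^{-s\hx}\eta$ converges for $\Gamma\in\cH^\pm$ and $\pm s\gg0$, if we integrate along the fibers first.

\subsection{Mirror cycles of point classes}
For $c\ne0$, reduction of the pole order gives an algebraic $d$-form $\eta_c$ on $M$, polynomial in $s$, such that $e^{-s\hx}\eta_c$ represents the Leray residue
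$$(\deg c-1)!\,\Res\frac{X^{su+\bar c}\,\Omega}{H^{\deg c}} .$$
Put $\eta_0=z\varpi$ and $\Pi_c(\Gamma)=2\pi\ii\int_\Gamma e^{-s\hx}\eta_c$. The identity $dH\wedge\iota_m\Omega=(\partial_mH)\Omega$ gives
\begin{equation}\label{eqn:Euler}
s\,\Pi_0=\sum_jm(\bar b_j)\,a_j\Pi_{b_j}.
\end{equation}
The same relation holds for the $\Phi_c$, term by term, because $\Phi_{b_j}=-\partial\Phi_0/\partial a_j$.

The next construction is familiar from the theory of GKZ systems \cite{Beukers, MH}.

\begin{lemma}\label{lem:point}
For each point class $\cE$ there is a compact cycle $\gamma\in H_d(\tM;\bZ)$, flat in $a$, with $\Pi_c(\gamma)=\Phi_c(\cE)$ for all $c$.
\end{lemma}

\begin{proof}
By \eqref{eqn:Euler} we may assume $c\ne0$. Number the rays of $\sigma$ by $1,\dots,r$, and let $H_\sigma$ be the sum of the corresponding terms of $H$. The $y_i$ are homogeneous coordinates on a quotient of $\check T$ of degree $|G_\sigma|$. Normalize them by $y_r=e^{\pi\ii}$. If $\deg\xi=k$, then on the universal cover
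$$\frac{X^{\bar\xi}\,\Omega}{H_\sigma^k}=\pm\frac1{|G_\sigma|}\,\frac{\prod_i(y_i/a_i)^{\xi_i}}{(y_1+\dots+y_r)^k}\bigwedge_{i<r}d\log y_i .$$
Let $\gamma$ be the Pochhammer cycle \cite[Section 6]{Beukers}. It is a compact integral cycle in the universal abelian cover of $\{y_1+\dots+y_{r-1}=1\}\subset(\bC^*)^{r-1}$, and
$$\int_\gamma\prod_{i<r}y_i^{\xi_i-1}\,dy_1\cdots dy_d=\frac{\prod_{i<r}(1-e^{2\pi\ii\xi_i})\Gamma(\xi_i)}{\Gamma(\xi_1+\dots+\xi_{r-1})}.$$
For $k=1$ and a suitable orientation, the reflection formula turns this into
$$2\pi\ii\,(k-1)!\int_\gamma\Res\frac{X^{\bar\xi}\,\Omega}{H_\sigma^k}=\frac1{|G_\sigma|}\prod_{i\in\sigma}(1-e^{2\pi\ii\xi_i})\,a_i^{-\xi_i}\Gamma(\xi_i).$$
The operator $-\partial/\partial a_r$ replaces $\xi$ by $\xi+b_r$ on both sides, so the identity holds for all $k\ge1$.

For small $q$, the cycle $\gamma$ deforms to a cycle on $\tM$. A fixed tube around $\gamma$ computes the residues on the deformed cycle. On this tube we have the uniformly convergent expansion
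$$\frac{(k-1)!}{H^k}=\sum_n\frac{(k+\sum n_j-1)!}{H_\sigma^{k+\sum n_j}}\prod_{j\notin\sigma}\frac{(-a_jX^{\bar b_j})^{n_j}}{n_j!}.$$
Integrating term by term gives \eqref{eqn:Phi} for $\cO_{\fp_\sigma}$. To tensor with $\cO(\sum k_iD_i)$, translate the Pochhammer cycle by $\log y_i\mapsto\log y_i-2\pi\ii k_i$.
\end{proof}

\section{Genus-zero descendant mirror symmetry and integral structures}\label{sec:genus0}

By Lemma \ref{lem:K}(b) and Proposition \ref{prop:charges}, the cycles of Lemma \ref{lem:point} have a period matrix of rank $E$. So they span $\cH^\pm\otimes\bQ(t)$. Hence for each $\Gamma\in\cH^\pm$ there is a $\bQ(t)$-combination $\cE$ of point classes, locally independent of $a$, with $\Pi_c(\Gamma)=\Phi_c(\cE)$ for all $c$. We put $F(\Gamma)=F(\cE)$. This vector solves \eqref{eqn:QDE} and satisfies
$$(\Theta_c,F(\Gamma))=a^cz^{\deg c}\,\Pi_c(\Gamma).$$
The following proposition adapts the comparison of $R$-matrices in \cite{FLZ}.

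\begin{proposition}\label{prop:R}
With suitable orientations, $F(\Gamma_p^+)\sim(2\pi z)^{r/2}e^{-s\lambda_p}R_p(z)$ as $s\to+\infty$.
\end{proposition}

\begin{proof}
We first show that, up to a sign independent of $c$, the expansion of $z^{\deg c}\Pi_c(\Gamma_p^+)$ is the formal stationary phase expansion at $p$ of
\begin{equation}\label{eqn:LG}
\int e^{-sW}Y^c\,d\log Y_0\wedge\Omega .
\end{equation}
Take $H$ as one of the local coordinates on $\check T$, and integrate first over $(Y_0,H)$. For an amplitude $\varphi$ independent of $Y_0$, integration by parts gives
\begin{align*}
\iint e^{-s(Y_0H+\hx)}\varphi\,Y_0^{k-1}dY_0\,dH&=z^{k-1}\iint e^{-sY_0H}\,\partial_H^{k-1}(e^{-s\hx}\varphi)\,dY_0\,dH\\
&=\pm2\pi\ii\,z^k\,\partial_H^{k-1}(e^{-s\hx}\varphi)\big|_{H=0}.
\end{align*}
For the second equality, absorb $\hx-\hx|_{H=0}$ into $Y_0H$ by a shift of $Y_0$. The last expression is the Leray residue. This proves the claim for $c\ne0$. The case $c=0$ follows because the integrals \eqref{eqn:LG}, multiplied by $s^{\deg c}$, also satisfy \eqref{eqn:Euler}.

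Hence $F(\Gamma_p^+)\sim(2\pi z)^{r/2}e^{-s\lambda_p}R'_p$ for some $R'_p\in\bH[[z]]$. By \eqref{eqn:W}, its coefficients are convergent series in $q$. At $q=0$, the amplitude $a^cY^c$ equals $\prod y_i^{c_i}$ if $c$ lies in $\sigma$, and vanishes otherwise. The integral then factors. For $c$ in $\sigma$, Stirling's formula gives
$$(\Theta_c,R'_p)=\pm|G_\sigma|^{-1}\prod_iw_i^{c_i-1/2}\,\sG_{c_i}(z/w_i).$$
Comparing with \eqref{eqn:classical} and \eqref{eqn:Theta0}, we can orient $\Gamma_p^+$ so that $R'_p=R_p$ at $q=0$.

Near a general $a$ the expansion is uniform and may be differentiated, so $e^{-s\lambda_p}R'_p$ solves \eqref{eqn:QDE}. The series $U=(R_{p'}(-z),R'_p(z))$ therefore satisfies
$$z\,dU=(d\lambda_p-d\mathsf u_{p'})\,U .$$
If $U\ne0$, its lowest term in $z$ shows that $d\lambda_p=d\mathsf u_{p'}$. So $dU=0$ in all cases. Thus $U$ equals its value $\delta_{pp'}$ at $q=0$, and $R'_p=R_p$.
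\end{proof}

In particular, the coefficients of $R$ and of $\sA_{g,n}$ converge. By \eqref{eqn:ancestor}, each $Z_{g,n}$ is a meromorphic function of the $s_j$.

\begin{theorem}\label{thm:genus0}
There are unique maps $\mir^\pm:K^\pm\to\cH^\pm$ such that $\Pi_c(\mir^\pm(\cE))=\Phi_c(\cE)$ for all $c\in C\cap N$. They are isomorphisms of $\bZ[t^{\pm1}]$-modules.
\end{theorem}

The case $c=0$ is the formula of Theorem \ref{intro:genus0}.

\begin{proof}
It suffices to treat $K^+$. By Proposition \ref{prop:R}, the vectors $F(\Gamma_p^+)$ are holomorphic and form a basis for all large real $s$. This gives uniqueness and linearity.

Let $\cE\in K^+$. Lemmas \ref{lem:K}(b) and \ref{lem:point} give $h_p\in\bZ[t^{\pm1}]$ with
$$F(\cE)=\sum_p\frac{h_p(t)}{\varrho(t)}F(\Gamma_p^+),\qquad t=e^{-2\pi\ii s}.$$
The left side is holomorphic for $s>0$ by Proposition \ref{prop:charges}. So $h_p/\varrho$ has no pole on the unit circle. Up to a unit, $\varrho$ is a monic integral polynomial with all its roots on that circle. Hence $h_p/\varrho\in\bZ[t^{\pm1}]$, and this defines $\mir^+(\cE)$.

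Let $D(t)\in\bZ[t^{\pm1}]$ be the determinant of $\mir^+$. Propositions \ref{prop:charges} and \ref{prop:R} give $|D(e^{-2\pi\ii s})|\sim e^{\nu s}$ as $s\to+\infty$, for some real $\nu$. By periodicity, $|D|=1$ on the unit circle. By Parseval's identity, the squares of the coefficients of $D$ sum to $1$. So $D=\pm t^k$ is a unit.
\end{proof}

\section{The fundamental bidifferential}\label{sec:B}

\subsection{Admissible differentials}
A \emph{differential} is a $t$-invariant holomorphic section $f$ of the dual of $V$ over $\bC\setminus\Delta$. We suppress the factor $d\lambda$ and write $\partial=\partial/\partial\lambda$. We call $f$ \emph{decaying} if, for some $\varepsilon>0$, each $f_\alpha$ is $O(e^{-\varepsilon|\Re\lambda|})$ as $\Re(\lambda)\to\pm\infty$ with $\Im(\lambda)$ bounded. The monodromy at both ends is quasi-unipotent, so this means that $f_\alpha$ is a convergent sum of terms \eqref{eqn:Nilsson} with $\nu>0$.

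A decaying differential vanishes on the radical of $\inner{-,-}$, provided it is holomorphic there at the critical values. Indeed, for $\alpha$ in the radical, $f_\alpha$ is then a finite sum $\sum_k\lambda^k\varphi_k(e^{\lambda/n})$, where each $\varphi_k$ is holomorphic on $\bC^*$ and vanishes at $0$ and $\infty$.

\begin{definition}\label{def:admissible}
A differential $f$ is \emph{admissible} if near each critical value $\lambda_0$, with $x=\lambda-\lambda_0$,
$$f_\alpha=\sum_p\inner{\alpha,\delta_p}\,h_p(x)+\text{holomorphic}\qquad\text{for all }\alpha .$$
The sum is as in \eqref{eqn:PL}. We require $h_p\in x^{1/2}\bC\{x\}[x^{-1}]$ if $d$ is odd, and $h_p\in\bC\{x\}\log x+\bC\{x\}[x^{-1}]$ if $d$ is even.
\end{definition}

Admissibility is preserved by $\partial$, and by multiplication by periodic functions that are holomorphic at $\Delta$. The period $f$ of an algebraic $d$-form is admissible. Indeed, take $h_p=\frac12f_{\delta_p}$ for odd $d$, and $h_p=-\frac1{2\pi\ii}f_{\delta_p}\log x$ for even $d$. The remainder is single-valued by \eqref{eqn:PL} and is $o(|x|^{-1})$, so it is holomorphic.

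Let $\phi\in\bH$. By the degree bounds in \eqref{eqn:basis},
$$s^{d+1}\sum_{c\in\cC}\pi_c(z)\,z^{\deg c}\,\eta_c=\sum_{k\ge0}s^k\eta^{(k)}$$
is a polynomial in $s$ whose coefficients are algebraic forms. Define admissible differentials by
$$\theta(\phi)_\alpha=\sum_k\partial^k\int_\alpha\frac{\eta^{(k)}}{d\hx},\qquad\theta(s^k\phi)=\partial^k\theta(\phi).$$

\begin{lemma}\label{lem:decay}
The differentials $\theta(\chi)$, $\chi\in\bH[s]$, are decaying.
\end{lemma}

\begin{proof}
Integrate $e^{-s\lambda}\theta(\phi)_{\delta_p}$ along the ray of $\Gamma_p^+$, from a distant point to infinity. By integration by parts, the result differs from $\frac{s^{d+1}}{2\pi\ii}(\phi,F(\Gamma_p^+))$ by an entire function. Since $\mir^+$ is onto, Proposition \ref{prop:charges} and Lemma \ref{lem:Aclasses}(a) show that it has no pole on $\bR_{\ge0}$. A term \eqref{eqn:Nilsson} produces a pole at $s=-\nu$, so only exponents $\nu>0$ occur. The translates of the $\delta_p$ span $V$. The other end is treated with $\mir^-$.
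\end{proof}

\begin{lemma}\label{lem:independent}
The vanishing cycles over one critical value are linearly independent modulo the radical.
\end{lemma}

\begin{proof}
For odd $d$, their Gram matrix is twice the identity. Let $d$ be even, and suppose that $\delta=\sum n_p\delta_p$ lies in the radical. Then $\theta(\phi)_\delta=0$ for all $\phi$, by Lemma \ref{lem:decay}. By Proposition \ref{prop:R}, the termwise Laplace transform of the Taylor series of $\theta(\phi)_{\delta_p}$ consists of the negative powers of $s$ in $-\ii(2\pi s)^{d/2}(\phi,R_p)$. So $\sum n_pe_p$ is killed by all coefficients of $R$ of degree greater than $d/2$.

At $q=0$, the matrix $R(-z)$ is diagonal in the fixed point basis, with entries $\prod_i\sG_{v_i}(z/w_i)$. For $0\le y<1$ we have
$$B_k(y)=-2\,k!\,(2\pi)^{-k}\bigl(\cos(2\pi y-\pi k/2)+o(1)\bigr).$$
The $|w_i|$ are distinct, so the smallest one dominates along a subsequence of $k$. Hence the logarithm of each entry diverges, and no entry is a polynomial. Thus finitely many of the coefficients in question have no common kernel at $q=0$. The same then holds for small $q$, so all $n_p$ vanish.
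\end{proof}

Consequently, for admissible $f$, each $h_p$ is determined modulo $\bC\{x\}$, and \eqref{eqn:PL} gives $f_{\delta_p}=h_p(x)-h_p(e^{2\pi\ii}x)$. Define
$$[f]_p=-\int e^{-sx}h_p(x)\,dx\ \in s^{d/2}\,\bC((z)).$$
The integral is taken term by term over the Hankel contour, which comes from $+\infty$ and circles $0$ counterclockwise. Explicitly, in the odd case and in the even case respectively,
\begin{equation}\label{eqn:table}
\frac{x^k}{2\Gamma(k+1)}\mapsto s^{-k-1};\qquad-\frac{x^k\log x}{2\pi\ii\,k!}\mapsto s^{-k-1},\quad-\frac{(-1)^kk!}{2\pi\ii\,x^{k+1}}\mapsto s^k .
\end{equation}
The \emph{symbol} $\sym(f)\in\bH((z))$ is defined by
\begin{equation}\label{eqn:symbol}
[f]_p=-\ii\,(2\pi s)^{d/2}\bigl(\sym(f),R_p(z)\bigr)\qquad\text{for all }p .
\end{equation}
We have $\sym(\partial f)=s\,\sym(f)$, and Proposition \ref{prop:R} gives $\sym(\theta(\chi))=\chi$. The bound $f=O(|x|^{-d/2})$ at all critical values is equivalent to $\sym(f)\in z\bH[[z]]$. The symbol determines $f$, because it determines the $f_{\delta_p}$ and the vanishing cycles span $V$. All this applies equally when $f$ has poles away from $\Delta$.

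\subsection{Periods}
A 1-chain in $\bC\setminus\Delta$ with coefficients in $V$ and boundary at a point $b$ sweeps out a class in $H_d(\tM,M_b;\bC)$. Up to homology, such a chain is a sum of the simple loops of a distinguished system of paths from $b$. The loop with initial coefficient $\alpha$ sweeps out $-\sum_p\inner{\alpha,\delta_p}\Gamma_p$, where the $\Gamma_p$ are the thimbles over its path. By Lemma \ref{lem:independent}, every class arises in this way. If the class is zero, all these intersection numbers vanish, and then $f_\alpha$ is holomorphic inside each loop for every admissible $f$.

It follows that the integral of $f$ times an entire function over the chain depends only on the class. Adding a ray from $b$ to infinity, we obtain $\int_\Gamma e^{-s\lambda}f$ for $\Gamma\in\cH^\pm\otimes\bC$, whenever it converges at infinity. Integration by parts is valid for these integrals. For periods of forms they agree with the integrals over $\Gamma$, by Fubini's theorem. Thus
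\begin{equation}\label{eqn:leaf}
2\pi\ii\int_\Gamma e^{-s\lambda}\,\theta(\chi)=s^{d+1}\bigl(\chi(s),F(\Gamma)\bigr).
\end{equation}
A compact cycle is represented by a closed chain. So its images in $\cH^+$ and $\cH^-$ give the same integral.

A decaying admissible $f$ is \emph{normalized} if $\int_A\lambda^jf=0$ for all A-cycles $A$ and $0\le j<d$. Equivalently, $\int_Ae^{-s\lambda}f=O(s^d)$ at $s=0$.

\begin{proposition}\label{prop:normalized}
The normalized differentials are exactly the $\theta(\chi)$ with $\chi\in\bH[s]$.
\end{proposition}

\begin{proof}
For an A-cycle $A$ we have $F(A)=O(z)$. So $\theta(\chi)$ is normalized by \eqref{eqn:leaf}.

Conversely, let $f$ be decaying and admissible. For $\Gamma\in\cH^\pm$, its transform is holomorphic on a half-plane $\pm\Re(se^{\ii\vartheta})>-\varepsilon$. Define meromorphic $\bH$-valued functions $\chi^\pm$ on these half-planes by
\begin{equation}\label{eqn:chi}
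2\pi\ii\int_\Gamma e^{-s\lambda}f=s^{d+1}\bigl(\chi^\pm(s),F(\Gamma)\bigr),\qquad\Gamma\in\cH^\pm .
\end{equation}
By Proposition \ref{prop:charges} and Theorem \ref{thm:genus0}, $\chi^\pm$ has no pole in $\pm\Re(se^{\ii\vartheta})\ge0$ except possibly at $0$. On the overlap, both functions satisfy \eqref{eqn:chi} for the compact cycles of Lemma \ref{lem:point}. The vectors $F(\gamma)$ of these cycles span $\bH$ for general $s$. So $\chi^+$ and $\chi^-$ glue to a meromorphic function $\chi$ on $\bC$ whose only possible pole is $0$.

The ray of $\Gamma_p^+$ can be rotated slightly in either direction without meeting $\Delta$. Watson's lemma therefore gives $\int_{\Gamma_p^+}e^{-s\lambda}f\sim e^{-s\lambda_p}[f]_p$ on the whole closed half-plane, and likewise for each $\theta(\phi)$. By \eqref{eqn:symbol} and \eqref{eqn:leaf}, $\chi\sim\sym(f)$ there. The same argument with the $\Gamma_p^-$ shows that $\chi$ has polynomial growth on the opposite closed half-plane. By Liouville's theorem, $\chi$ is a Laurent polynomial, and it equals $\sym(f)$.

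Now suppose that $f$ is normalized. Apply \eqref{eqn:chi} to the A-cycles given by Lemma \ref{lem:Aclasses}(b). The left side is $O(s^d)$, and the vectors $sF(A)$ form a basis at $s=0$. So $\chi$ is holomorphic at $0$, and hence a polynomial. Then $f=\theta(\chi)$, since both have the same symbol.
\end{proof}

\subsection{Construction of the bidifferential}
If $f$ vanishes on the radical, write $f_\alpha=\inner{\alpha,\vec f\,}$. For two such differentials, put $\inner{f,f'}=\inner{\vec f,\vec f'}$. This is a single-valued function of $e^{-\lambda}$.

\begin{lemma}\label{lem:residue}
Let $f,f'$ be admissible and vanish on the radical, with symbols $\chi,\chi'$. The sum of the residues of $\inner{f,f'}\,d\lambda$ over $\Delta/2\pi\ii\bZ$ is the coefficient of $s^{-1}$ in
$$(2\pi\ii)^{d-1}s^d\bigl(\chi(-s),\chi'(s)\bigr).$$
\end{lemma}

\begin{proof}
Locally, $\vec f$ is $\sum h_p\delta_p$ plus a holomorphic vector. For odd $d$, this vector is orthogonal to the $\delta_p$, so the singular part of $\inner{f,f'}$ is that of $2\sum h_ph'_p$. For even $d$, it is that of $\sum(h_pf'_{\delta_p}-f_{\delta_p}h'_p)$. In both cases, the term indexed by $p$ has residue equal to the coefficient of $s^{-1}$ in
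$$-\frac1{2\pi\ii}\,[f]_p(e^{\pi\ii}s)\,[f']_p(s).$$
It suffices to check this on the monomials \eqref{eqn:table}. In the odd case, with $[f]_p=s^{-k-1}$ and $[f']_p=s^k$, both sides are $-\sin(\pi k)/2\pi$. In the even case, with $[f]_p=s^k$, $[f']_p=s^{-k-1}$ and $k\ge0$, both sides are $-(-1)^k/2\pi\ii$, and both are antisymmetric in $f,f'$. Now sum over $p$, using \eqref{eqn:symbol} and the unitarity of $R$.
\end{proof}

The integrals in condition (iv) of Theorem \ref{intro:B} are taken over chains avoiding $\mu+2\pi\ii\bZ$. They do not depend on this choice, because $\lambda^j(\lambda-\mu)^{-d-1}$ has no residue for $j<d$.

\begin{theorem}\label{thm:B}
There is a unique $B$ satisfying (i)--(iv) of Theorem \ref{intro:B}. It is symmetric. Its symbol in the first variable is
\begin{equation}\label{eqn:Bsymbol}
\sym\bigl(B(-,\mu)\bigr)=\sum_{k\ge0}\sum_lz^{k+1}\phi_l\otimes\theta\bigl((-s)^k\phi_l\bigr)(\mu),
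\end{equation}
and
\begin{equation}\label{eqn:translation}
(\partial_\lambda+\partial_\mu)B=\sum_l\theta(\phi_l)(\lambda)\otimes\theta(\phi_l)(\mu).
\end{equation}
\end{theorem}

\begin{proof}
Fix a regular value $\mu$ and $\beta\in V_\mu$.

\emph{Uniqueness.} The difference of two solutions is a normalized differential with symbol in $z\bH[[z]]$. It vanishes by Proposition \ref{prop:normalized}.

\emph{Existence.} Suppose that $\theta(\chi)_\alpha(\mu)=0$ for all $\chi\in\bH[s]$. Then every $\theta(\phi)_\alpha$ vanishes identically. Continuing to any critical value, we get $\sum_p\inner{\alpha,\delta_p}R_p=0$. So $\alpha$ is orthogonal to all vanishing cycles and lies in the radical. Hence the values $\theta(\chi)(\mu)$ give all functionals on $V_\mu$ that vanish on the radical. Choose $\chi$ with $\theta(\chi)_\alpha(\mu)=\inner{\alpha,\beta}$ for all $\alpha$. Locally, this choice can be made holomorphic in $\mu$. Put
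$$G=\frac{\theta(\chi)}{1-e^{\mu-\lambda}},\qquad G'=(-1)^d(2\pi\ii)^{d-1}\partial^dG .$$
Then $G$ is admissible and decaying, and it has a simple pole at $\mu$ with residue $\inner{-,\beta}$. So $G'$ satisfies (i) and (iii). It satisfies (iv) by integration by parts. Let $\chi'$ be the part of $\sym(G')$ that is polynomial in $s$, and set
$$B(-,\mu)=G'-\theta(\chi').$$
This satisfies all four conditions. By uniqueness, the local constructions glue as $\mu$ and $\beta$ vary.

\emph{The symbol.} Apply the residue theorem to $\inner{\theta(s^k\phi),G}\,d\lambda$ on the sphere with coordinate $e^{-\lambda}$. By decay, there is no residue at $0$ or $\infty$. The residue at $\mu$ is $(-1)^{d-1}\theta(s^k\phi)_\beta(\mu)$. By Lemma \ref{lem:residue}, the critical values contribute $(-1)^{d+k}$ times the coefficient of $z^{k+1}$ in $(\phi,\sym(G'))$. This proves \eqref{eqn:Bsymbol}. Applying $s+\partial_\mu$ to it shows that the two sides of \eqref{eqn:translation} have the same symbol, so they are equal.

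\emph{Symmetry.} By \eqref{eqn:translation}, the difference $D_{\alpha\beta}(\lambda,\mu)=B_{\alpha\beta}(\lambda,\mu)-B_{\beta\alpha}(\mu,\lambda)$ is locally a function of $\lambda-\mu$. Moving $\lambda$ around a small circle about a critical value is then the same as moving $\mu$ around a small circle about a regular value. So it has no effect on $D$. By \eqref{eqn:PL}, $\sum_p\inner{\alpha,\delta_p}D_{\delta_p\beta}=0$ for all $\alpha$. Lemma \ref{lem:independent} gives $D_{\delta_p\beta}=0$. The vanishing cycles span $V$, so $D=0$.
\end{proof}

\section{All-genus descendant mirror symmetry}\label{sec:allgenus}

\subsection{Topological recursion}
Write $\lambda=\lambda_p+\zeta^2/2$. For admissible $f$, define $f^\flat_p\in\bC((\zeta^2))\,d\zeta$ by
\begin{equation}\label{eqn:flat}
\int e^{-s\zeta^2/2}f_p^\flat=(2\pi s)^{(1-d)/2}\,[f]_p .
\end{equation}
Here $\int e^{-s\zeta^2/2}\zeta^{2k}d\zeta=\sqrt{2\pi}\,(2k-1)!!\,s^{-k-1/2}$ for all $k\in\bZ$. Thus, up to a constant, $\flat$ integrates the singular part of $f$ a total of $(d-1)/2$ times. For $d=1$, it takes the part of $f$ that is anti-invariant under $\zeta\mapsto-\zeta$. Set
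$$(\omega_{0,1})_\alpha=\partial^{d-2}\int_\alpha\frac{\varpi}{d\hx},\qquad\omega_{0,2}=B .$$
For $d=1$, the first formula means $\omega_{0,1}=\hat y\,d\hx$ with $d\hat y=\varpi$. In all cases, $\sym(\omega_{0,1})=z^2\one$ by Proposition \ref{prop:R}.

Apply $\flat$ to the first variable of $B$, and then coefficientwise to the second. By \eqref{eqn:Bsymbol}, the double Gaussian transform of the result $B^{\flat\flat}_{pp'}$ is
\begin{equation}\label{eqn:edge}
-2\pi\sqrt{s_1s_2}\,\frac{\delta_{pp'}}{s_1+s_2}+2\pi\sqrt{z_1z_2}\,\frac{\delta_{pp'}-(R_p(z_1),R_{p'}(z_2))}{z_1+z_2},
\end{equation}
expanded in powers of $s_2/s_1$. The first term is the transform of the anti-invariant part of $\delta_{pp'}\,d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$. The second is the transform of a power series. To evaluate $B^{\flat\flat}_{pp}$ at $(\zeta,-\zeta)$, we replace the first summand by the full double pole.

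In the stable range, with $J=(\mu_1,\dots,\mu_n)$, define
\begin{multline}\label{eqn:TR}
\omega_{g,n+1}(\mu,J)=\sum_p\Res_{\zeta=0}\frac{\int_{-\zeta}^{\zeta}B^\flat(-,\mu)}{2\bigl(\omega_{0,1}^\flat(\zeta)-\omega_{0,1}^\flat(-\zeta)\bigr)}\Bigl(\omega^{\flat\flat}_{g-1,n+2}(\zeta,-\zeta,J)\\
+\sideset{}{'}\sum_{\substack{g_1+g_2=g\\J_1\sqcup J_2=J}}\omega^\flat_{g_1,|J_1|+1}(\zeta,J_1)\,\omega^\flat_{g_2,|J_2|+1}(-\zeta,J_2)\Bigr).
\end{multline}
The operation $\flat$ is taken at $p$, in the variables evaluated at $\pm\zeta$. The prime excludes the terms containing $\omega_{0,1}$.

For $d=1$ this is the usual recursion. Indeed, the invariant parts of the usual correlators are holomorphic and vanish at $\zeta=0$, so their products have no residue against the kernel, and the mixed terms cancel. Some references, including \cite{FLYZ}, integrate the kernel from $\zeta$ to $-\zeta$, which multiplies the stable $\omega_{g,n}$ by $(-1)^n$. Our signs refer to \eqref{eqn:TR}.

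We recall the graph sum theorem for local spectral curves in this normalization.

\begin{theorem}[{Eynard \cite{Eynard}, Dunin-Barkowski--Orantin--Shadrin--Spitz \cite{DOSS}}]\label{thm:DOSS}
Consider a semi-simple Frobenius algebra $\bH$ and a unitary matrix $R(z)$, and let $\sA_{g,n}$ be given by Givental's graph sum. For $\chi\in\bH((z))$, define $\chi^\flat_p\in\bC((\zeta^2))\,d\zeta$ by
$$\int e^{-s\zeta^2/2}\chi_p^\flat=-\ii\sqrt{2\pi s}\,(\chi,R_p(z)).$$
Take the local spectral curve on which $\omega_{0,1}=(z^2\one)^\flat$ and the anti-invariant part of $\omega_{0,2}$ has transform \eqref{eqn:edge}. Its stable correlators are
$$(-1)^{g-1+n}\,\sA_{g,n}(-s_1,\dots,-s_n)^{\flat\cdots\flat}.$$
\end{theorem}

Here the second term of \eqref{eqn:edge} gives Givental's edge weight, and $\omega_{0,1}$ gives the vertex and dilaton weights. The usual statement has no factor $-\ii$ and no sign. Inserting that factor rescales $\omega_{0,1}$ and the leaves, which produces $(-\ii)^{2-2g-n}\,\ii^n=(-1)^{g-1+n}$.

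\subsection{The all-genus descendant mirror theorem}
For $(g,n)=(0,2)$, we represent thimbles by Hankel contours around their rays. We use one small width in the first variable and a different one in the second. The product of two such contours stays at a positive distance from the poles of $B$.

\begin{theorem}\label{thm:main}
For $2g-2+n>0$,
\begin{equation}\label{eqn:omega}
\omega_{g,n}=(-1)^{g-1+n}\,\theta^{\otimes n}\bigl(\sA_{g,n}(-s_1,\dots,-s_n)\bigr).
\end{equation}
In particular, $\omega_{g,n}$ is symmetric and normalized in each variable. Formula \eqref{eqn:main} holds for all $g\ge0$ and $n\ge1$.
\end{theorem}

\begin{proof}
By \eqref{eqn:Bsymbol} and induction, each stable $\omega_{g,n}$ is a finite sum of products of differentials $\theta(\chi)$. By \eqref{eqn:symbol} and \eqref{eqn:flat}, we have $f^\flat=\sym(f)^\flat$. Applying $\flat$ to all variables turns \eqref{eqn:TR} into the local recursion of Theorem \ref{thm:DOSS}. Since a differential is determined by its symbol, Theorems \ref{thm:DOSS} and \ref{thm:Givental} give \eqref{eqn:omega}.

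By \eqref{eqn:leaf} and Theorem \ref{thm:genus0},
$$2\pi\ii\,z^{d-1}\int_{\mir^+(\cE)}e^{-s\lambda}\theta(\chi)=s^2\bigl(\chi(s),F(\cE)\bigr).$$
Comparing \eqref{eqn:omega} with \eqref{eqn:ancestor} proves \eqref{eqn:main} in the stable range.

For $(g,n)=(0,1)$, integration by parts shows that the right side of \eqref{eqn:main} is $\Pi_0(\mir^+(\cE))=(\one,F(\cE))$. The integral converges for all $s>0$, by the argument of Lemma \ref{lem:decay}.

For $(g,n)=(0,2)$, we claim that $B$ is bounded near the product of the contours. When one variable stays bounded, this follows from the construction of $B$ and its symmetry. The general case follows by integrating \eqref{eqn:translation} in the direction $(e^{\ii\vartheta},e^{\ii\vartheta})$, since the $\theta(\phi_l)$ decay. We may therefore integrate by parts in \eqref{eqn:translation}, which gives
$$(2\pi\ii)^2(z_1z_2)^{d-1}\iint e^{-s_1\lambda-s_2\mu}B=\frac{s_1^2s_2^2}{s_1+s_2}\bigl(F(\cE_1),F(\cE_2)\bigr).$$
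By \eqref{eqn:ancestor}, the right side is $-Z_{0,2}(\cE_1,\cE_2)$.
\end{proof}

\subsection{The full torus}\label{sec:full}
Now let $u\in N$ be primitive with $\epsilon=\deg u>0$. The definitions of $K^+$, $\kappa_z$, $\tau$ and $Z_{g,n}$ are unchanged, and so are Lemma \ref{lem:K} and Theorem \ref{thm:Givental}. Put
$$\cX'=\cX\times\bC,\qquad u'=(u,-\epsilon).$$
Then $u'$ is a Calabi-Yau cocharacter of $\cX'$. Genericity of $u$ in Theorem \ref{intro:full} means genericity of $u'$.

Give the new lattice point the coefficient $1$. The mirror of $\cX'$ is $\{H+X_0=0\}\cong\check T\setminus M$, of dimension $r-1$, and
$$e^{-\hx}=X^{\bar u}(-H)^{-\epsilon}.$$
Pushforward along the zero section identifies $K^+(\cX)$ with $K^+(\cX')$, since it matches the bases in Lemma \ref{lem:K}. Composing with Theorem \ref{thm:genus0} for $\cX'$ gives an isomorphism $\mir^+$ from $K^+(\cX)$ to the relative homology of this fibration. Let $\omega^\epsilon_{0,1}$ and $\omega^\epsilon_{0,2}$ be the initial data for $\cX'$. Define $\omega^\epsilon_{g,n}$ by \eqref{eqn:TR}, with the right side of \eqref{eqn:flat} multiplied by $\sG_0(z/\epsilon)$.

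\begin{theorem}\label{thm:full}
Formula \eqref{eqn:full} holds for all $g\ge0$, $n\ge1$, $\cE_j\in K^+(\cX)$ and $z_j>0$. If $u\in C$, then $K^+(\cX)$ is the whole equivariant $K$-group.
\end{theorem}

\begin{proof}
The orbifolds $\cX$ and $\cX'$ have the same state space, mirror map, quantum product and operator $S$. The pairing of $\cX'$ is that of $\cX$ divided by $-\epsilon$. The matrix $R(-z)$ is characterized by \eqref{eqn:QDE} and \eqref{eqn:classical}, as shown in the proof of Proposition \ref{prop:R}. So for $\cX'$ it is $\sG_0(-z/\epsilon)$ times the matrix for $\cX$.

The factor inserted in \eqref{eqn:flat} cancels this scalar. Hence the modified $\flat$ is the one in Theorem \ref{thm:DOSS} for the $R$-matrix of $\cX$ and the rescaled pairing. Rescaling the pairing multiplies the genus-$g$ correlators in Givental's formula by $(-\epsilon)^{g-1}$. The proof of Theorem \ref{thm:main} now gives
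$$(-1)^{g-1+n}\prod_j\bigl(2\pi\ii\,z_j^{r-2}\bigr)\int e^{-\sum s_j\lambda_j}\omega^\epsilon_{g,n}=(-\epsilon)^{g-1}\double{\frac{\kappa'_1}{z_1(z_1+\hpsi)},\dots,\frac{\kappa'_n}{z_n(z_n+\hpsi)}}^{\cX}_{g,n}.$$
Here $\kappa'_j$ is the framing on $\cX'$ of the pushforward of $\cE_j$. By \eqref{eqn:kappa},
$$\kappa'_j=z_j\,\Gamma(1-s_j\epsilon)\bigl(1-e^{-2\pi\ii s_j\epsilon}\bigr)\kappa_{z_j}(\cE_j)=\frac{2\pi\ii\,z_j\,e^{-\pi\ii s_j\epsilon}}{\Gamma(s_j\epsilon)}\,\kappa_{z_j}(\cE_j).$$
Substituting gives \eqref{eqn:full}. Finally, if $u\in C$, every point of $\cX$ has a limit under $u$ at $0$, so $\cX^+=\cX$.
\end{proof}

\end{document}
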